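# Tree-depth Determines the AC⁰ Formula Complexity of Subgraph Isomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** The colored subgraph isomorphism problem $\mathrm{SUB}(G)$ has constant-depth formulas of size $O(n^{\mathrm{td}(G)})$. Kush and Rossman proved an $n^{\tilde\Omega(\mathrm{td}(G)^{1/3})}$ lower bound for such formulas and conjectured that the true exponent is linear in the tree-depth. We prove the AC⁰ case of this conjecture: for every pattern $G$, constant-depth formulas for $\mathrm{SUB}(G)$ require size $n^{\Omega(\mathrm{td}(G))}$. The hidden constant depends on neither the pattern nor the depth. The proof replaces excluded minors by an obstruction that captures tree-depth up to a constant factor, and extends the pathset framework to a sequential computation running on this obstruction.

## 1 Introduction

Fix a graph $G$ without isolated vertices. An instance of $\mathrm{SUB}(G)$ is a graph on $V(G)\times[n]$. The task is to decide whether there are vertices $(v,i_v)$, one for each $v\in V(G)$, such that $(u,i_u)$ and $(v,i_v)$ are adjacent whenever $uv\in E(G)$. Our formulas have unbounded fan-in AND and OR gates, with negations at the leaves. Size is the number of leaves. Counting gates instead changes the exponent of $n$ by at most 2.

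The *tree-depth* $\mathrm{td}(G)$ is the least number of levels in a rooted forest on $V(G)$ such that every edge of $G$ joins a vertex to one of its ancestors. Recursing along this forest gives constant-depth formulas of size $O(n^{\mathrm{td}(G)})$. The best published converse known to us is the following.

**Theorem 1.1** (Kush and Rossman [7]). *Formulas for $\mathrm{SUB}(G)$ that are monotone, or have depth $o(\log n)$, require size $n^{\tilde\Omega(\mathrm{td}(G)^{1/3})}$.*

The same paper conjectures a lower bound of $n^{\Omega(\mathrm{td}(G))}$ on formula size. We establish this bound in constant depth.

**Theorem 1.2** (Main result). *There is an absolute constant $c>0$ such that, for every pattern $G$, every $d$ and all sufficiently large $n$, depth-$d$ formulas for $\mathrm{SUB}(G)$ have size at least $n^{c\cdot\mathrm{td}(G)}$.*

Thus the AC⁰ formula size of $\mathrm{SUB}(G)$ is $n^{\Theta(\mathrm{td}(G))}$ for all $G$. The proof uses constant depth. It does not cover the whole range $o(\log n)$, or monotone formulas of unbounded depth, and it gives no bound on the invariant $\tau(G)$ of [7]. We make no attempt to optimize $c$.

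### 1.1 Corollary in finite model theory

A sentence of quantifier rank $r$ unfolds into constant-depth formulas of size $O(n^r)$. This gives the following.

**Corollary 1.3.** *A first-order sentence defining $\mathrm{SUB}(G)$ has quantifier rank $\Omega(\mathrm{td}(G))$, even if it uses arbitrary numerical predicates.*

### 1.2 Outline of the proof

Section 3 finds in $G$ a recursively nested *network* of well-linked subgraphs, joined by flows of bounded congestion.

Section 4 runs a computation on this network. Each well-linked subgraph alternates, for many rounds, between table lookups and multiplication by a matrix all of whose minors are nonzero. The product is certified as the unique minimizer of a quadratic form supported on the edges of the subgraph. This avoids the logarithmic cost of routing.

Sections 5 and 6 prove a lower bound for the computation. The depth bound enters in Lemma 6.5, where the number of rounds is taken to be much larger than the depth.

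### 1.3 Related work

The pathset framework is due to Rossman [12, 13]. Our conditional parameter $\Delta(A|U)$, our rule $(\dagger)$ and the square-root argument of Lemma 6.3 adapt the corresponding devices of [12] and [7]. Theorem 1.1 passes through the excluded-minor approximation of tree-depth [3, 6], which we do not use.

Li, Razborov and Rossman [8] proved an $n^{\Omega(\mathrm{tw}/\log\mathrm{tw})}$ bound for AC⁰ circuits using random graphs with independent edges. Rosenthal [11] showed that those distributions cannot give a circuit bound with exponent linear in the tree-width.

Enforcing linear relations through quadratic forms goes back to Behrend [2], and was applied to clique detection by Abboud, Lewi and Williams [1]. Simulating a problem through an embedding of bounded load follows Marx [10]. The link between nonzero minors and disjoint paths is in the spirit of Lindström [9].

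## 2 Preliminaries

### 2.1 Graphs and flows

For $P\subseteq V(H)$, let $N(P)$ be the set of vertices outside $P$ with a neighbor in $P$, and let $\mathrm{td}(P)=\mathrm{td}(H[P])$. Tree-depth is monotone under subgraphs, equals its maximum over components, and drops by at most 1 when a vertex is deleted.

Disjoint paths are vertex-disjoint, and a path may be a single vertex. A *flow* is a finite family of walks with nonnegative rational weights. Its *value* is its total weight. Its *congestion* at a vertex is the total weight of visits to that vertex.

**Definition 2.1.** A nonempty set $W$ is *well linked* in $H$ if, for every $Y\subseteq V(H)$, all but at most $20|Y|$ vertices of $W$ lie in one component of $H-Y$.

**Lemma 2.2.** *If $W$ is well linked in $H$, then any two weightings $W\to[0,\lambda]\cap\mathbb Q$ with the same total are joined by a flow in $H$ of congestion at most $20\lambda$.*

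*Proof.* Give each vertex capacity $20\lambda$. A cut that removes $Y$ must also remove all sources or all sinks in a component that misses at most $20\lambda|Y|$ of either weighting. Apply the max-flow min-cut theorem. ∎

### 2.2 Networks

Throughout the paper, $Q=10^{10}$.

**Definition 2.3.** A *network* $\nu$ of rational *width* $w>0$ and *length* $q$ consists of *mixers* $\beta_0,\dots,\beta_q$ of width $w$, and *stages* $1,\dots,q$. Each stage has finitely many *children*. A child $j$ is a network of some width $w_j$, with a rational *share* $0<a_j\le w_j$. The shares in a stage sum to at most $w$. Stage $i$ has the following *links*:

- for each child $j$, a link of size $a_j$ from $\beta_{i-1}$ to the first mixer of $j$, and another from the last mixer of $j$ to $\beta_i$;
- a *bypass* of size $w-\sum_j a_j$ from $\beta_{i-1}$ to $\beta_i$.

We require one of two alternatives. Either $q=1$ and there are no children, in which case $\nu$ is *atomic* and $\mathrm{val}(\nu)=0$. Or every stage has total share at least $Qw/q$, in which case $q\ge Q$ and
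$$\mathrm{val}(\nu)=w+\min_j\mathrm{val}(j).$$

**Definition 2.4.** An *embedding* of a network in $G$ assigns to every mixer, at every level of nesting, a *host* $(H,W)$, where $H\subseteq G$ and $W$ is well linked in $H$. To every link it assigns a flow whose value is the size of the link, going between uniform weightings of the two sets $W$. The *load* of a vertex is its total congestion, plus $w/|W|$ for each mixer of width $w$ whose host graph contains it.

**Theorem 2.5.** *Every connected graph $G$ has an embedded network of value $\Omega(\mathrm{td}(G))$ with all loads $O(1)$.*

**Theorem 2.6.** *Suppose that a connected pattern $G$ has an embedded network of value $v$ with all loads at most $\kappa$. Then constant-depth formulas for $\mathrm{SUB}(G)$ require size $n^{\Omega(v/\kappa)}$.*

The constants in both theorems are absolute. Theorem 1.2 follows by applying them to a component of maximum tree-depth, after setting all edge variables of the other components to 1.

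## 3 Networks of value $\Omega(\mathrm{td}(G))$

This section proves Theorem 2.5. We fix the following absolute constants, in order:
$$L=64000Q,\quad \delta=\frac1{10L},\quad M=\frac{160}{\delta^3},\quad \epsilon=\frac1{LM^4},\quad N_0=\frac{10Q}{\epsilon},\quad \delta'=\frac{\delta}{8N_0^2},$$
$$N_1=\frac{81Q}{\delta'^2},\quad C_1=4(N_0+N_1)+7,\quad C=(2C_1+1)L,\quad C'=4C+14.$$

### 3.1 Knots and atoms

A pair $(H,Z)$ with $\emptyset\ne Z\subseteq V(H)$ is a *knot of level $D$* if, whenever $|Y|<|Z|/10$, some component of $H-Y$ has tree-depth at least $D$ and contains all but at most $3|Y|$ vertices of $Z$. This component is unique, and we call it *big*. In particular, $Z$ is well linked in $H$. The knot is *tight* if, for all such $Y$, every other component has tree-depth less than $D-C|Z|$.

Given $\lambda,\theta\ge1$, put $\psi(P)=\mathrm{td}(P)-\lambda|N(P)|$. A *$(\lambda,\theta)$-atom* is an inclusion-minimal set $P$ with $\psi(P)\ge\theta$. Atoms are connected. A *packing* is a family of pairwise disjoint, nonadjacent atoms.

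**Lemma 3.1.**

*(a) Let $\mathcal P$ be a maximal packing of atoms contained in a set $V_0$. Every connected $R\subseteq V_0$ with $\psi(R)\ge\theta+\lambda+1$ meets $N(P)$ for some $P\in\mathcal P$.*

*(b) If $P$ is an atom and $\emptyset\ne Z\subseteq N(P)$, then $(H[P\cup Z],Z)$ is a knot of level $\mathrm{td}(P)-|Z|\ge\theta$. Its big components miss at most $2|Y|$ vertices of $Z$. It is tight if $\lambda=2C+6$.*

*Proof.* (a) Deleting a vertex lowers $\psi$ by at most $\lambda+1$, so $R$ properly contains an atom. If $R$ avoids every $N(P)$, then it lies inside one member of $\mathcal P$, or it is disjoint from and nonadjacent to all of them. The first contradicts minimality of atoms, and the second maximality of $\mathcal P$.

(b) Let $|Y|<|Z|/10$, and let $P'$ be a component of $P\setminus Y$ with $\mathrm{td}(P')\ge\mathrm{td}(P)-|Y|$. Since $\psi(P')\le\psi(P)$, we have $|N(P')|\ge|N(P)|-|Y|$. Also $N(P')\subseteq N(P)\cup(Y\cap P)$. Hence all but $2|Y|$ vertices of $Z$ lie outside $Y$ and are adjacent to $P'$.

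If $R$ is any other component, then $R\cap P$ has at most $3|Y|<|Z|/2$ neighbors in $P\cup Z$. So $|N(R\cap P)|\le|N(P)|-|Z|/2$. Now $\psi(R\cap P)\le\psi(P)$ gives $\mathrm{td}(R)\le\mathrm{td}(P)-\lambda|Z|/2+|Z|$, which implies tightness. ∎

**Lemma 3.2.** *Let $(H,Z)$ be a knot of level $D\ge C'|Z|+1$. Then $H-Z$ contains disjoint induced tight knots $(H_j,Z_j)$ of level at least $D-C'|Z|$, with $\sum_j|Z_j|\ge|Z|/10$. Moreover, the vertices of $\bigcup_jZ_j$ are joined to $Z$ by disjoint paths that otherwise avoid every $H_j$.*

*Proof.* Take a maximal packing of $(2C+6,\,D-C'|Z|)$-atoms of the graph $H-Z$, with neighborhoods taken in that graph. If $|Y|<|Z|/10$, the big component of $H-Y$ contains a connected set $R$ avoiding $Z$, with $\mathrm{td}(R)\ge D-|Z|$ and $N(R)\subseteq Y$. By Lemma 3.1(a), $R$ meets some $N(P)$. Menger's theorem therefore gives at least $|Z|/10$ disjoint paths from $Z$ to $\bigcup_PN(P)$, each meeting $Z$ only at its start and $\bigcup_PN(P)$ only at its end.

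A path that enters an atom stays in it until its last vertex. Assign such a path to that atom. Assign every other path to an atom adjacent to its last vertex. For each atom $P$ that receives a path, let $Z_P$ be the set of last vertices of its paths. Let $H_j=H[P\cup Z_P]$, and let $Z_j$ consist of the first vertices of these paths in $H_j$.

Deleting $Y$ from $H_j$ destroys at most $|Y|$ of the paths, and at most $2|Y|$ of them end outside the big component of $(H_j,Z_P)$. So $(H_j,Z_j)$ is a tight knot by Lemma 3.1(b). Finally, truncate the paths at the sets $Z_j$. ∎

### 3.2 The tree of frames

A *frame* is a knot $(H,Z)$, with $H$ an induced subgraph of $G$, together with two *ports* $I,O\subseteq Z$, each of size at least $\delta'|Z|/2$. Its *order* is $t=|Z|$ and its *interior* is $V(H)\setminus Z$. An *access flow* is a flow in $H$ of value 1 and congestion $O(1/t)$ starting in a port.

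**Lemma 3.3.** *Every frame of order $t$ and level $D$ has a scale $m\ge t$ and a family of child frames of level at least $D-O(m)$. The children's graphs lie in its interior. A vertex lies in at most $N_0$ of them, and in only one if it is interior to one. The frame is of one of three types.*

- ***Terminal.*** *There are no children and $D=O(m)$. There is a well-linked set $W$ of size $m$, with access flows to $W$ from both ports.*

- ***Star.*** *The children are tight, and their ports are their whole sets $Z_j$. There is a number $\Sigma$ with $m/800\le\Sigma=O(m)$ such that their orders are at most $\Sigma/(80Q)$ each and sum to at least $\Sigma/20$. If the frame is tight, then $\Sigma\ge80Qt$. Outside the children's interiors there are a subgraph with a well-linked set $W$ of size $\Omega(m)$, access flows to $W$ from both ports, and paths of total congestion $O(1)$ joining every vertex of every $Z_j$ to $W$.*

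- ***Chain.*** *There is a tree whose nodes are a packing of $N_0$ atoms $P$ with $\delta m\le|N(P)|<2m$. Any two of these neighborhoods are joined by at least $\delta m/4$ disjoint paths in $H$. For each tree edge, the two neighborhoods are joined by a bundle of $\Omega(m)$ disjoint paths avoiding all $N_0$ atoms. There are access flows avoiding these atoms from $I$ to some $N(P_I)$ and from $O$ to some $N(P_O)$.*

  *The children are the knots $(H[P\cup Z'],Z')$, where $Z'=N(P)\setminus Z$, for at least $N_0/4-2$ nodes $P\ne P_I,P_O$. These nodes have degree at most 2 and are pairwise nonadjacent in the tree. Each child has order at least $\delta m/2$. Its port $I$ consists of ends of its bundle toward $P_I$. Its port $O$ consists of ends of its other bundle, or of the same bundle if it is a leaf.*

*Proof.* Choose a largest set $Z^*$, of size $m$, such that $(H,Z^*)$ is a knot of level $D-C_1m$ whose big components agree with those of $(H,Z)$ for $|Y|<\delta t/10$. The set $Z$ qualifies, so $m\ge t$. From now on, "big" refers to $Z^*$.

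Call a set *central* if it meets the big component whenever $|Y|<\delta m/4$. By Menger's theorem, two central sets are joined by at least $\delta m/4$ disjoint paths. Likewise, either port is joined to any central set by at least $\delta't/8$ disjoint paths.

Put $\theta=D-2C_1m$. If $\theta\le C'm$, the frame is terminal, with $W=Z^*$. Otherwise take a maximal packing of $(1,\theta)$-atoms of $H$ avoiding $Z\cup Z^*$. Call a member $P$ *medium* if at least $\delta m$ disjoint paths join $Z^*$ to $N(P)$.

For medium $P$, the set $N(P)$ is central, since all but $4|Y|$ of these paths lie in the big component. Also $|N(P)|<2m$. Otherwise, choose $2m$ vertices of $N(P)$ that include $\lceil\delta m\rceil$ ends of these paths. By Lemma 3.1(b), they form a knot in $H$ of level $\theta$. When $6|Y|<\delta m$, one of the paths lies in both big components. This contradicts the maximality of $m$.

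**Case 1: at least $N_0$ medium atoms have $|N(P)\cap Z|<\delta'm$.** Fix $N_0$ of them. For any bipartition of these atoms, the two unions of neighborhoods are central. Inclusion-minimal paths between the unions avoid all $N_0$ atoms. So some pair of atoms across the bipartition is joined by a bundle of at least $\delta m/(4N_0^2)=2\delta'm$ paths. The pairs with such a bundle therefore contain a spanning tree.

To obtain the access flows, stop the paths from a port when they first meet one of the neighborhoods, and keep the most popular neighborhood.

At least half of the tree nodes have degree at most 2, and at least half of those form an independent set. Remove $P_I,P_O$ from this set to obtain the children. Each bundle at a child has at least $\delta'm$ ends outside $Z$, and these form a port. This is a chain frame.

In the other two cases we first find the following:

- a subfamily $\mathcal S$ of the packing, and nonempty sets $Z_P\subseteq N(P)$ for $P\in\mathcal S$, such that $\Sigma=\sum|Z_P|$ satisfies the stated bounds and $|Z_P|\le\min\{m,\Sigma/(80Q)\}$;
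- a central set $W$, well linked in a subgraph avoiding $\bigcup\mathcal S$;
- paths of total congestion $O(1)$, avoiding $\bigcup\mathcal S$, from every vertex of every $Z_P$ to $W$.

Atoms for which $Z_P$ turns out to be empty are discarded.

**Case 2: at least $N_1$ medium atoms have $|N(P)\cap Z|\ge\delta'm$.** Fix $N_1$ of them. Since $|Z|\le m$, Cauchy–Schwarz gives one of them, $P_0$, such that the sets $Z_P=N(P)\cap N(P_0)\cap Z$ for $P\ne P_0$ have total size at least $(N_1\delta'^2-1)m\ge80Qm$. Take $W=N(P_0)$, which is well linked in $H[P_0\cup W]$, and use trivial paths.

**Case 3: there are fewer than $N_0+N_1$ medium atoms.** Let $|Y|<m/10$. Delete $Z$, $Z^*$ and the neighborhoods of all medium atoms from the big component. Some remaining component $R$ has
$$\psi(R)\ge D-C_1m-(4N_0+4N_1+5)m\ge\theta+2.$$
By Lemma 3.1(a) and Menger's theorem, at least $m/10$ disjoint paths join $Z^*$ to the neighborhoods of non-medium atoms.

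Let $\mathcal S$ be a minimal family of non-medium atoms for which the maximum number $k$ of such paths is at least $m/200$. Then $k\le m/200+\delta m\le m/100$. Let $Y_0$ be a corresponding separator of size $k$.

Write $\ell(Y)\le3|Y|$ for the number of vertices of $Z^*$ outside the big component of $H-Y$. Choose $Y_1\supseteq Y_0$ with $|Y_1|<m/10$ maximizing $\ell(Y_1)-4|Y_1|$. Comparison with $Y_0$ gives $|Y_1|\le4k\le m/25$. Let $H'$ be the big component of $H-Y_1$, and let $W=Z^*\cap V(H')$. Then $H'$ avoids $\bigcup\mathcal S$, and $|W|\ge0.88m$, so $W$ meets every big component. By maximality, $\ell(Y_1\cup Y)\le\ell(Y_1)+4|Y|$ for $|Y|<m/20$. Thus $W$ is well linked in $H'$.

When $|Y|<k/4$, the big component contains one of the $k$ paths. So at least $k/4\ge m/800$ disjoint paths join $W$ to $\bigcup_{P\in\mathcal S}N(P)$. Stop each at its first vertex in this union, and put that vertex into $Z_P$ for one adjacent $P\in\mathcal S$. Then $|Z_P|<\delta m\le\Sigma/(80Q)$.

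Suppose that the frame is tight and $m<Lt$. For a non-medium $P$, a set $Y$ of fewer than $\delta m<t/10$ vertices separates $Z^*$ from $N(P)$. Then $H-Y$ has two components of tree-depth at least $\theta-m\ge D-Ct$: the big one, and one meeting $P$. This contradicts tightness. So a tight frame has $\Sigma\ge Lt/800=80Qt$.

**Completing Cases 2 and 3.** Give $P\in\mathcal S$ *weight* $|Z_P|$ and *capacity* $8|Z_P|/\Sigma$. Spread a unit of flow evenly over $\Omega(t)$ disjoint paths from $I$ to $W$, and send it along one path at a time. When flow is about to enter an atom of $\mathcal S$, deposit at the current vertex as much as the atom's remaining capacity allows, and let the rest continue. Flow crosses only saturated atoms, and these have total weight at most $\Sigma/8$.

Partition $\mathcal S$ into at most 16 classes, each of weight at most $\Sigma/8$. Keep the flow that reached $W$ and the flow deposited at the most popular class. Its value is at least $1/16$. By Lemmas 3.1(b) and 2.2, each deposit can be routed through its atom $P$ to a uniform weighting of $Z_P$, and from there to $W$. The congestion is $O(1/t)$, since different atoms have disjoint sets of deposit vertices. Rescaling gives an access flow that meets atoms of total weight at most $\Sigma/4$. Do the same for $O$.

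The untouched atoms have weight at least $\Sigma/2$. Applying Lemma 3.2 to their knots $(H[P\cup Z_P],Z_P)$ gives the children of a star frame. ∎

Start from the frame $(G,\{v\})$ of level $\mathrm{td}(G)$, where $v$ is any vertex, and apply the lemma recursively. This produces a finite tree of frames.

### 3.3 Assembling the network

A child in a chain cannot carry all the traffic of its ancestors once the scale has fallen too far. We therefore use only alternate ranges of scales. The unused ranges leave room to route traffic around the smaller frames.

Weight the children of a star by their orders, and those of a chain equally. For $r\in\{0,1\}$ we define $\Phi_r(F)$ recursively. Let $x_r$ be the largest number such that the children with $\Phi_r\ge x_r$ carry at least half the weight, and call those children *good*. For a terminal frame let $x_r=0$. Put $\Phi_r(F)=x_r$ if $F$ is a chain frame with $\lfloor\log_Mm\rfloor\not\equiv r\pmod 2$, and $\Phi_r(F)=x_r+m$ otherwise.

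In a non-terminal frame, some child has both $\Phi_0\le x_0$ and $\Phi_1\le x_1$. By induction, $\Phi_0+\Phi_1=\Omega(D)$ for frames of level $D$. Fix $r$ such that $\Phi=\Phi_r$ is $\Omega(\mathrm{td}(G))$ at the root. Call the numbers $M^i$, for integers $i\equiv r\pmod2$, *active*.

A *module* of *rate* $a$ and *share* $b\le a$ in a frame consists of the following objects in $H$:

- an embedded network of width at least $b$;
- flows of value $b$ from $I$ to its first mixer and from its last mixer to $O$, uniform at the mixers;
- a *bypass* of value $a-b$ and a *spare flow* of value $a$, both from $I$ to $O$.

All our flows will leave and enter ports along multiples of the access flows. Their weight at a port vertex is therefore $O(a/t)$, with a constant that does not grow in the recursion.

**Linking modules in a chain frame.** Suppose that modules of a common rate $a=O(m)$ are given in $q$ children. Call the other nodes of the tree *relays*. By Lemmas 3.1(b) and 2.2, a relay $P$ can host a mixer of width $a$, and can pass flow between $O(1)$-bounded weightings of $N(P)$, with load $O(1)$.

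Take a walk in the tree from $P_I$ to $P_O$ that crosses the edges of the $P_I$–$P_O$ path once and all other edges twice. Send flow of value $a$ along it, through bundles and relays. On the first passage through one of the $q$ children, use its network and bypass. On a second passage, use its spare flow backwards. Send another flow of value $a$ directly along the $P_I$–$P_O$ path, using the spare flows of the children on that path, which are still unused. This provides the new spare flow.

Placing mixers at both ends of the walk and between consecutive first passages gives the mixers and links of a network of width $a$ and length $q$. Alternatively, when $q=1$ we may place no mixers. This *lifts* the child's module to the parent.

**Lemma 3.4.** *Every frame $F$ has a network of value at least $\epsilon\Phi(F)$ and width $w_F\ge m/(LM^2)$, with $w_F\ge t/M^2$ if $F$ is tight. Moreover:*

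*(a) Let $a\le M^2t$, and assume $a\le w_F$ if $F$ is a chain frame. Then this network belongs to a module of rate $a$ and share $\min\{a,w_F\}$.*

*(b) For every active $a\le2t/\delta$, there is a module of rate $a$ and share at least $\epsilon a$ whose network has value at least $\epsilon\Phi(F)$.*

*These modules have load $O(1)$.*

*Proof.* We construct the modules by induction, and bound the load at the end.

(a) In a terminal frame, take width $m$ and $Q$ stages, each with one atomic child of width and share $m$. Host all mixers at $W$.

In a star frame, take width $w_F=\Sigma/(80QM^2)$ and $Q$ stages, with mixers hosted at $W$. The good children have total order at least $\Sigma/40$. So we can greedily form $Q$ disjoint groups of them, each of total order at least $\Sigma/(80Q)$. In each group choose shares summing to $w_F$, in proportion to the orders $t_j$. These shares are at most $t_j/M^2$, so (a) applies to the children, which are tight. Connect their modules to $W$ by the paths of Lemma 3.3.

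In both cases, the flows to and from the ports, including the bypass and the spare flow, are routed through $W$.

In a chain frame, let $w_F$ be the largest active number that is at most $m$. Apply (b), with rate $w_F$, to the good children. There are at least $N_0/10=Q/\epsilon$ of them, so linking their modules gives a valid network. Attach the access flows, and scale the spare flow down to value $a$.

In all three cases the value is at least $w_F+\epsilon x_r\ge\epsilon\Phi(F)$.

(b) Starting at $F$, move to a good child as long as the current frame is a chain frame with scale in $[a/M,a)$. These moves do not decrease $\Phi$. Let $F'$ be the last frame of this *run*. Its order is at least $\delta a/(2M)\ge a/M^2$, so $w_{F'}\ge\epsilon a$. If $F'$ is not a chain frame, or has scale at least $a$, apply (a) to $F'$ with rate $a$ and lift the module to $F$.

Otherwise $F'$ is a chain frame with scale less than $a/M$, and $w_{F'}=a/M^2$. Apply (a) with rate $a/M^2$ and lift. It remains to add value $a-a/M^2$ to both the bypass and the spare flow.

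Here $F\ne F'$, so $F$ is a chain frame of scale $m\ge\delta a/2$. Before making the run, fix $\lceil\delta m/4\rceil\ge\delta^2a/8$ disjoint paths in $F$ between $N(P_I)$ and $N(P_O)$. A *segment* of a frame is a maximal subpath of one of these paths inside its graph. We choose the moves so that a frame of scale $m'$ in the run has at most $10m'/\delta$ segments.

This bound holds initially. A segment of a child with atom $P$ is either a whole segment of the parent lying in $P$, or contains or is next to a vertex of $N(P)$. If the parent has scale $m'$, there are at most $4m'$ segments of the second kind. There are at least $10/\delta$ good children, so one of them has at most $m'$ segments of the first kind. Its scale is at least $\delta m'/2$, so the bound persists.

Thus $F'$ meets fewer than $10a/(\delta M)=\delta^2a/16$ of the paths. Spread the missing flow evenly over the others. Connect it to the ports through $P_I$, $P_O$ and the access flows. Call this a *detour*.

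Finally we bound the load. Each frame that is used adds load $O(1)$, and only outside the interiors of its used children. The used frames having a given vertex in their interior form a branch. So that vertex is loaded only by the last frame of the branch and by at most $N_0$ of its children. The paths of a detour add load $O(1)$, and only inside the first frame of its run and outside the last. A run whose detour loads the vertex must therefore contain one of those $N_0+1$ frames. Different runs are disjoint, so the total load is $O(1)$. ∎

Applying Lemma 3.4(a) at the root proves Theorem 2.5.

## 4 Computing on a network

Fix an embedded network as in Theorem 2.6. The constants of Section 3 are not used again.

### 4.1 Mixing matrices

For a mixer with host $(H,W)$, let $\Gamma$ be obtained from $H$ by replacing each vertex with a clique of 20000 copies, and each edge with a complete bipartite graph. Designate 1000 copies of each vertex of $W$ as the *parties*. Write $m=1000|W|$ for their number.

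**Lemma 4.1.** *There is a positive definite symmetric integer matrix $\Omega$, indexed by $V(\Gamma)$ and supported on the diagonal and the edges, such that the restriction $\Psi$ of $\mathrm{adj}(\Omega)$ to the parties has all minors nonzero.*

*Proof.* Let $R,R'$ be sets of parties of equal size. Consider a separator between them, and let $Y$ be the set of vertices of $H$ all of whose copies it contains. All but $20000|Y|$ parties lie over one component of $H-Y$. Over that component, the separator contains all of $R$ or all of $R'$. So it has size at least $|R|$, and there are $|R|$ disjoint paths from $R$ to $R'$.

Let $\Omega$ be $3I$ minus the adjacency matrix of the union of these paths. Its inverse is block diagonal, with positive entries in each block. So the $(R,R')$ minor of $\mathrm{adj}(\Omega)$ is nonzero.

Each minor is therefore a nonzero polynomial in the permitted entries. The positive definite matrices form a nonempty open cone in this space, which contains an integer point where none of the polynomials vanishes. ∎

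Fix a prime $p$ that divides none of these minors and exceeds twice every absolute row sum of every $\mathrm{adj}(\Omega)$. A *digit* is an element of $\mathbb F_p^k$. Put $K=p^k$.

Multiply all widths, shares and flows by a large and sufficiently divisible integer $T$, to be chosen in terms of the depth. Widths and values refer to the scaled network from now on. A link of size $a$ becomes $a$ unit walks, which we distribute evenly among the parties at each end. Everything except $k$ is now fixed, and $k\to\infty$.

### 4.2 Cells and tables

In a mixer of width $w$, put $\Lambda=1000w/m$. Each party has one *cell* in each *layer* $1,\dots,\Lambda$, and $w/m$ *output cells* in layer $\Lambda+1$. Each walk starting at a party is assigned its own output cell of that party. This cell is an *input* of the party where the walk ends. A party has at most $w/m$ inputs.

A *transcript* $z$ assigns a digit $z_c$ to each cell $c$. If $z^s$ is the vector of digits in layer $s\le\Lambda$ of a mixer, put $x^s=\Psi z^s$. The *address* of a cell of party $v$ in layer $s$ consists of the digits of the inputs of $v$, followed by $x^1_v,\dots,x^{s-1}_v$.

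An *entry* is a cell together with a possible address. We write $e_c$ for the entry of $c$ at the address determined by $z$. A *table system* $X$ assigns a digit to every entry. A *test* asks whether a given entry holds a given digit.

**Lemma 4.2.** *There are a set $\mathcal Z$ of transcripts, of density $K^{-o(1)}$, and a map from table systems to instances of $\mathrm{SUB}(G)$, with the following properties.*

*(a) The instances have $n\le K^{O(\kappa T)}$, with an absolute constant. Each edge is a constant or a conjunction of $O(1)$ tests.*

*(b) Let $z\in\mathcal Z$, and suppose that every $X(e_c)$ either equals $z_c$ or has nonzero first coordinate. Then the instance is positive if and only if $X(e_c)=z_c$ for all $c$. Every such $z_c$ has first coordinate zero.*

*Proof.* A vertex of color $u$ is a list of:

- a digit for each visit of a walk to $u$;
- for each mixer, each copy $v$ of $u$ in its graph $\Gamma$ and each $s\le\Lambda$, a vector $y_v^s\in\mathbb Z^k$ with entries of absolute value less than $p^2/2$;
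- for each cell of a party over $u$, a digit with first coordinate zero;
- a *ledger*, described below.

We require the digits along each walk to equal the digit of its output cell. We require each cell's digit to equal the table entry at the address formed from the incoming walks and the vectors $y_v^s\bmod p$. Finally, lifting digits to $\{0,\dots,p-1\}^k$, we require for each mixer and each $s\le\Lambda$ that
$$\sum_{v,v'}\Omega_{vv'}\langle y^s_v,y^s_{v'}\rangle-2\det(\Omega)\sum_{\text{parties }v}\langle z^s_v,y^s_v\rangle\tag{1}$$
equal a prescribed integer.

Each summand of (1) is an integer of magnitude $O(k)$, determined by one list or by the lists of two adjacent colors. The ledger records all these summands, and must have the prescribed sums. Adjacent lists must have equal ledgers, and each summand is checked where it is determined. Since $G$ is connected, this enforces (1). There are $k^{O(1)}$ ledgers, and the rest of a list amounts to $O(\kappa T)$ digits. This proves (a).

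Given $z^s$, expression (1) has a unique minimizer, $y^s=\mathrm{adj}(\Omega)z^s$, where $z^s$ is extended by zeros. This minimizer lies in the permitted range. Among the transcripts whose digits all have first coordinate zero, the minimum values form only $k^{O(1)}$ different lists. Prescribe the most frequent list, and let $\mathcal Z$ be the set of these transcripts that attain it.

If $X(e_c)=z_c$ for all $c$, then $z$ gives a solution. Conversely, take any solution, and go through the layers in an order compatible with the links. If the solution agrees with $z$ so far, then it uses the entries $e_c$ in the next layer. Its digits there have first coordinate zero, so they equal $z_c$. Then (1) is at its minimum, which forces the correct $y^s$. This proves (b). ∎

Suppose now that $\mathrm{SUB}(G)$ has a constant-depth formula of polynomial size. Substitution gives a formula $F$ over tests, larger by only a constant factor. Let $d$ bound its depth; $d$ does not depend on $T$. We write $f\lesssim g$ for $f\le K^{o(1)}g$.

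## 5 The pathset framework

### 5.1 Visible leaves

Order the children of each gate. On a given input, a gate *selects* its first child having the same value as the gate. Given a formula and a set $\mathcal X$ of inputs, the root is *visible*. A child of a visible gate is visible if it is selected on some input in $\mathcal X$. Enlarging $\mathcal X$ preserves visibility.

**Observation 5.1.** *Suppose that $\mathcal X$ is indexed by a product of two sets, and that the entries tested by visible leaves do not depend on the second coordinate. Then neither do the values and selections of visible gates. In particular, fixing the second coordinate does not change what is visible.*

Indeed, a visible OR gate selects its first visible child of value 1, if there is one. Otherwise it has value 0 and selects its first child. AND gates are dual, and the claim follows by induction.

Fix a table system $X$, and let $z$ be uniformly random. An *instruction* adds a specified digit to a specified entry. The instruction of a cell $c$ adds $z_c-X(e_c)$ to $e_c$.

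We also allow a bounded number of extra cells, called *decoys*. A decoy $c$ of party $v$ in layer $s\le\Lambda$ has its own independent uniform digit $z_c$, which no address uses. Its entry $e_c$ belongs to an ordinary cell of $v$ in a layer at least $s$. The address consists of the inputs of $v$, then $x_v^1,\dots,x_v^{s-1}$, and then fixed digits.

The *cube* of a set $A$ of cells is the family of inputs obtained from $X$ by applying a subset of the instructions of $A$. The *trace* of a formula $h$ on $A$ is the set of $c\in A$ such that $e_c$ is tested by a leaf visible on this cube. We say that $h$ *sees* $A$ if the trace is all of $A$. By Observation 5.1, $h$ always sees its trace, with the same visible leaves.

We may assume that every gate of $F$ has at least two children. Repeatedly halve each list of children. The *nodes* of $F$ are its leaves, its gates and the resulting sub-gates, where a sub-gate with one child is identified with that child. Every non-leaf node has two *halves*.

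A child visible in a node is visible in the half containing it. So if $h$ sees $A$, then $A$ is the union of the traces of the two halves. A *descent* from $(h,A)$ repeatedly passes to a half and its trace. Each leaf lies below $O(\log K)$ nodes. Writing $|h|$ for size, we thus have
$$\sum_{h'\text{ at or below }h}|h'|\lesssim|h|.\tag{2}$$

### 5.2 The pathset bound

Let $\mathcal L(A)$ be the $\mathbb F_p$-span of the variables $z_c$ and the linear forms in the addresses of $c$, for $c\in A$. The values of these forms determine whether $h$ sees $A$. Define
$$\rho(A)=\dim\mathcal L(A)-|A|,\qquad \Delta(A|U)=\max_{U\subseteq S\subseteq A\cup U}\big(\rho(A\cup U)-\rho(S)\big)\ge0.$$
The function $\rho$ is submodular. Applying submodularity to $S$ and $U\cup B$ gives
$$\Delta(A|U)\le\Delta(B|U)+\Delta(A|U\cup B)\qquad\text{for }B\subseteq A.\tag{3}$$

Call a party *present* if it has a cell in $A$. In a given mixer, let $r_s(A)$ be the number of parties with a cell of $A$ in a layer greater than $s$. Let $f_s(A)$ be the number of ordinary cells of $A$ in layer $s$. Since all minors of $\Psi$ are nonzero modulo $p$,
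$$\rho(A)=\#\{\text{inputs of present parties that are not in }A\}+\sum_{\text{mixers}}\ \sum_{s=1}^{\Lambda}\min\{r_s(A),\,m-f_s(A)\}.\tag{4}$$

For an event $E$, let $\|E\|_U$ be its maximum conditional probability given the values of $\mathcal L(U)$. This is nondecreasing in $U$. If $E_1$ is determined by $\mathcal L(U\cup B)$, then $\|E_1\cap E_2\|_U\le\|E_1\|_U\|E_2\|_{U\cup B}$.

We use the following form of the switching lemma [4, 5]. Take a formula of constant depth $d$ and size $S\ge2$. Leave each variable free with probability $\lambda$, and otherwise set it uniformly. The restricted function has decision-tree depth at least $t$ with probability at most $(\lambda\cdot O(\log S)^d)^t$.

**Lemma 5.2.** *Fix $K^{O(1)}$ formulas of constant depth and size $K^{O(1)}$. For all but a $1/K$ fraction of table systems $X$, each of these formulas $h$ satisfies*
$$\|h\text{ sees }A\|_U\lesssim K^{-\Delta(A|U)}\qquad\text{for all }A,U.$$

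*Proof.* Seeing makes sense for any tuple of instructions. Fix $h$, a tuple $\sigma$ of $O(1)$ instructions, and constants $r$ and $\varepsilon>0$. Let $N(X)$ be the number of $r$-tuples $\sigma'$ such that $h$ sees $(\sigma,\sigma')$.

For each $i\le r$ and each entry, introduce a Boolean switch that adds a uniformly random digit to that entry. Introduce a switch for each instruction of $\sigma$ as well. Apply the switches to a uniform table system. Leave the switches of $\sigma$ free, and randomly restrict the others with $\lambda=K^{-\varepsilon}$. Let $X$ be the input obtained when all free switches are off. It is uniform, and independent of the restriction and the added digits.

Each test depends on $O(1)$ switches. So, except with probability $K^{-t\varepsilon+O(1)}$, the sub-gate formed by each initial segment of the children of each gate has decision-tree depth less than $t$. Its acceptance probability is then a multiple of $2^{-t}$. For a given gate these probabilities change monotonically, and each visible child other than the first changes them strictly. Hence only $O(1)$ leaves are visible on the set of all assignments to the free switches.

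Each $r$-tuple is realized by free switches, one for each $i$, with probability $K^{-r(1+\varepsilon)}$, independently of $X$. A realized tuple counted by $N(X)$ has all its entries tested by those visible leaves. So, outside the exceptional event, there are $O(1)$ such tuples. Taking expectations conditional on $X$,
$$N(X)K^{-r(1+\varepsilon)}\le O(1)+K^{O(1)}\Pr[\text{exceptional event}\mid X].$$
Take $t$ to be a large constant, apply Markov's inequality, and take a union bound over $h$ and $\sigma$. Letting $\varepsilon\to0$ slowly, all but a $1/K$ fraction of $X$ have $N(X)\lesssim K^r$ in every case.

Now let $U\subseteq S\subseteq A\cup U$, and fix the values of $\mathcal L(S)$. This fixes the instructions of $A\cap S$. The $K^{\dim\mathcal L(A\cup U)-\dim\mathcal L(S)}$ equally likely extensions give distinct tuples of instructions for $A\setminus S$. At most $K^{|A\setminus S|+o(1)}$ of them make $h$ see $A$. ∎

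### 5.3 Propagation along a network

Let $\nu$ be a network occurring at any level of nesting, and fix a set $A$. Let $\mu_i$ be the contribution to (4) of the layers of $\beta_i$. Let $\sigma_i$ be the contribution of the links and children of stage $i$. Let $\rho_\nu$ be the sum of all the $\mu_i$ and $\sigma_i$.

Let $o_i$ be the number of output cells of $\beta_i$ in $A$, and let $u_i$ be $w/m$ times the number of absent parties of $\beta_i$. Put
$$\alpha_\nu=(o_0+\rho_\nu)/w,\qquad\omega_\nu=(u_q+\rho_\nu)/w.$$

A *random child* $j$ is obtained by choosing a uniform stage, and then a child of it with probability proportional to its share. We write $\mathbb E_{j\in i}$ for the expectation conditional on stage $i$. Define a probability measure on cells by $\pi_\nu=\mathbb E_j\pi_j$. For atomic $\nu$, let $\pi_\nu$ be uniform on the output cells of $\beta_0$.

**Lemma 5.3.**

*(a) $\mu_i\ge\min\{o_i,u_i\}$ and $o_{i-1}+\sigma_i+u_i\ge w$.*

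*(b) If $e=o_a+\sum_{a<i\le b}(\sigma_i+\mu_i)<w$, then $o_i\le\mu_i$ and $u_i\ge w-e$ for $a<i\le b$. The same holds with the order of the mixers reversed and $o,u$ exchanged.*

*(c) For non-atomic $\nu$,*
$$\mathbb E_{j\in i}\,\alpha_j\le\frac{2q}{Qw}(o_{i-1}+\sigma_i),\qquad\mathbb E_{j\in i}\,\omega_j\le\frac{2q}{Qw}(u_i+\sigma_i).$$
*If $\alpha_\nu<1$, then $\mathbb E_j\alpha_j\le2\alpha_\nu/Q$, and likewise for $\omega$.*

*(d) $\pi_\nu(A)\le\alpha_\nu$ and $1-\pi_\nu(A)\le\omega_\nu$.*

*Proof.* We use induction on $\nu$. The first inequality of (a) holds because every layer has $r_s\ge o_im/w$ and $m-f_s\ge u_im/w$.

For a child $j$, let $\mathrm{in}_j$ count the walks of its incoming link that end at present parties. Let $\mathrm{out}_j$ count the walks of its outgoing link whose cells are not in $A$. Its first mixer has $u\ge a_j-\mathrm{in}_j$, and its last has $o\ge a_j-\mathrm{out}_j$.

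If $\mathrm{in}_j+\rho_j<a_j$, then its first mixer has $u>\mu$, hence $o\le\mu$. By (b), its last mixer then has $o\le\rho_j$. So, whether or not this condition holds,
$$\mathrm{in}_j+\rho_j+\mathrm{out}_j\ge a_j,\qquad\alpha_j\le2(\mathrm{in}_j+\rho_j)/a_j.$$
Symmetrically, $\omega_j\le2(\mathrm{out}_j+\rho_j)/a_j$.

A walk counted by $\mathrm{in}_j$ is counted by $o_{i-1}$ or by the link terms of $\sigma_i$. A walk counted by $\mathrm{out}_j$ is counted by $u_i$ or by those link terms. Each bypass walk is counted by one of the three. Summing over the stage proves the rest of (a) and the displayed bounds in (c).

Part (b) follows from (a) one stage at a time. Indeed $u_i\ge w-o_{i-1}-\sigma_i>\mu_i$, which forces $o_i\le\mu_i$. The last assertion of (c) follows from (b) by averaging over stages. Part (d) follows from (a) for atomic networks, and from (c) and induction otherwise. ∎

## 6 The lower bound

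Let $\eta=10^{-4}$ and $\gamma=\eta/10$. Fix $X$ satisfying Lemma 5.2 for the nodes of $F$ and for all the formulas $h^S$ constructed in Section 6.3. The latter form a polynomial-size family that does not depend on $X$.

For a network $\nu$ at any level, let $\partial\nu$ be the set of ordinary cells of the two mixers to which it is linked in its parent. For the outermost network, $\partial\nu=\emptyset$. On supersets of $\partial\nu$, formula (4) splits as $\rho=\rho_{\rm in}+\rho_{\rm out}$. Here $\rho_{\rm in}=\rho_\nu+\mathrm{out}_\nu$ depends only on the cells in $\nu$, and $\rho_{\rm out}$ only on the others. So $\Delta=\Delta_{\rm in}+\Delta_{\rm out}$ when $U\supseteq\partial\nu$. Both parts are nonnegative and satisfy (3).

**Theorem 6.1.** *Let $T$ be sufficiently large. Suppose that $A_0$ and $U\supseteq\partial\nu$ have no decoys in $\nu$, and that $\pi_\nu(A_0)\ge\frac14+\alpha_\nu(U)/\eta$. Then every node $h$ satisfies*
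$$\|h\text{ sees }A_0\|_U\lesssim|h|\,K^{-\gamma\,\mathrm{val}(\nu)-\Delta_{\rm out}(A_0|U)}.$$

*Proof of Theorem 2.6.* For uniform $X$ and $z$, with probability $K^{-o(1)}$ we have $z\in\mathcal Z$ and every $X(e_c)$ has nonzero first coordinate. By Lemma 4.2, $F$ then computes AND on the cube of all ordinary cells. By Observation 5.1, it sees all of them. This has probability $K^{-o(1)}$ over $z$ for some $X$ satisfying Lemma 5.2.

Theorem 6.1, for the outermost network with $U=\emptyset$, now gives $|F|\ge K^{\gamma Tv-o(1)}$. Given $n$, we can choose $k$ with $K\ge n^{\Omega(1/(\kappa T))}$ in Lemma 4.2. The factor $T$ cancels, so the exponent is independent of the depth. ∎

We prove Theorem 6.1 by induction on $\nu$. The atomic case is Lemma 5.2. So fix a non-atomic $\nu$, together with $A_0$ and $U$. Write $\bar B=B\cup U$ and $\phi=\gamma\min_j\mathrm{val}(j)$. No set below has decoys inside a child of $\nu$.

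Say that an event $E\subseteq\{h\text{ sees }A\}$ has *gain* $g$ if
$$\|E\|_U\lesssim|h|K^{-\phi-g-\Delta_{\rm out}(A|U)}.$$
Our goal is gain $\gamma w$ for $A_0$. We may freely split an event into $O(1)$ cases. In particular, we may fix any subsets of $A$ that arise in an argument. By (2) and (3), we have the following rule.

> $(\dagger)$ Let $B\subseteq A$. Suppose that $E$ implies one of the events $E_{h'}\subseteq\{h'\text{ sees }B\}$, for $h'$ at or below $h$, each determined by $\mathcal L(\bar B)$ and of gain $g$. If $\|E\|_{\bar B}\lesssim K^{-g'-\Delta_{\rm out}(A|\bar B)}$, then $E$ has gain $g+g'$. By Lemma 5.2, one may always take $g'=\Delta_{\rm in}(A|\bar B)\ge0$.

### 6.1 Rich sets

The hypothesis gives $o_0(U)+\rho_\nu(U)\le\eta w$. By Lemma 5.3,
$$\pi_j(U)\le\alpha_j(U)\le\eta/100\quad\text{with probability at least }1-200/Q\text{ over }j.\tag{5}$$
Call a set $B$

- *rich* if some child has $\pi_j(B)\ge\frac14+\alpha_j(U)/\eta$;
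- *large* if $\Pr_j[\pi_j(B)\ge\frac12]\ge0.02$;
- *tame* if, after omitting at most three stages, $\sum_i(\mu_{i-1}+\sigma_i+\mu_i)\le10w$ for the set $\bar B$.

Large sets are rich by (5). The set $A_0$ is rich by Lemma 5.3(c) and averaging.

**Lemma 6.2.** *If $B$ is rich, then "$h$ sees $B$" has gain 0. If $B$ is also not tame, it has gain $w$.*

*Proof.* Let the child $j$, in stage $i$, witness richness. Apply the induction hypothesis to $j$ with $U'=U\cup\partial j$. Its outside term is $\Delta_{\rm out}(B|U)$ plus a nonnegative contribution $\Delta'$ from the part of $\nu$ outside $j$. This gives gain $\Delta'\ge0$.

Let $\rho'$ consist of the terms of $\rho_{\rm in}$ in that part. Then $\Delta'\ge\rho'(B\cup U')-\rho'(U')$. Adding two whole mixers exposes at most $2w$ inputs, and $\mathrm{out}_\nu\le w$. So $\rho'(U')\le\rho_\nu(U)+3w\le4w$.

If $B$ is not tame, then the stages other than $i-1,i,i+1$, together with their adjacent mixers, contribute more than $5w$ to $\rho_\nu(\bar B)$. Adding $\partial j$ does not change these terms. Hence $\Delta'\ge w$. ∎

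For a given $\bar B$, call $\beta_i$ *low* if $o_i\le\mu_i$, and *high* otherwise. A high mixer has $u_i\le\mu_i$.

Suppose that $B$ is tame. By Lemma 5.3(a), a stage from a low mixer to a high one contributes at least $w$ to the sum defining tameness. So there are at most 13 such stages, and at most 14 from high to low. Discard the high-to-low stages and the three omitted ones. Lemma 5.3(c) shows that the remaining stages contribute at most $20/Q$ to $\mathbb E_j\min\{\alpha_j,\omega_j\}$. Markov's inequality and Lemma 5.3(d) give
$$\Pr_j\big[\alpha_j(\bar B)\le\eta/100\ \text{ or }\ \pi_j(\bar B)\ge0.99\big]\ge0.997.\tag{6}$$

**Lemma 6.3.** *Let $A$ be large, and let $C\subseteq A$ satisfy $\Delta_{\rm in}(C|U)\ge\eta w$. The event that $h$ sees $A$, and that $h$ or one of its halves sees $C$, has gain $\eta w/2$.*

*Proof.* Call the event $E$. Applying Lemma 5.2 to $C$ and then to $A$ gives
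$$\|E\|_U\lesssim K^{-\eta w-\Delta_{\rm out}(A|U)}.\tag{7}$$

Descend from $(h,A)$ as long as some half has a rich trace, and fix the final set $D$. A leaf sees at most one ordinary cell, so the final node is not a leaf. Thus $D$ is rich, and is a union of two sets that are not rich. If $D$ is not tame, we are done by Lemma 6.2 and $(\dagger)$.

Suppose that $D$ is tame. Every child satisfying (5) has $\pi_j(\bar D)\le0.53$. By (6), $\alpha_j(\bar D)\le\eta/100$ with probability at least $0.99$. Since $A$ is large, one such child has $\pi_j(A)\ge\frac12$. The induction hypothesis for that child gives
$$\|h\text{ sees }A\|_{\bar D}\lesssim|h|K^{-\phi-\Delta_{\rm out}(A|\bar D)}.$$
Combining this with Lemma 6.2 for $D$, and with (2) and (3), we get
$$\|E\|_U\lesssim|h|^2K^{-2\phi-\Delta_{\rm out}(A|U)}.$$
Take the geometric mean of this bound and (7). ∎

### 6.2 The target mixer

By Lemma 6.2, we may assume that $A_0$ is tame. It is then large, by (5), (6) and $\pi_\nu(A_0)\ge\frac14$.

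Some index $i^*\in[q/20,19q/20]$ has $o_{i^*}(\bar A_0)\ge w/100$. Otherwise, every high mixer in this range, except possibly the first, would have $\sigma_i+\mu_i\ge0.99w$. All but 14 mixers in the range would then be low. Lemma 5.3(c,d) would give $\pi_\nu(A_0)\le0.1+20/q+20/Q<\frac14$, a contradiction.

Call $\beta_{i^*}$ the *target*, and let $m$ and $\Lambda$ refer to it. By Lemma 5.3(b), at most $\eta m$ of its parties are present in $U$. Call $B$ *live* if at least $m/200$ of its parties are present in $\bar B$.

**Lemma 6.4.** *A live set $B$ with $\Delta_{\rm in}(B|U)<\eta w$ is large.*

*Proof.* We have $\rho_\nu(\bar B)\le\rho_{\rm in}(U)+\eta w\le2w$. Suppose that all mixers before the target, or all mixers after it, have $o_i(\bar B)>\eta w$. At most $2/\eta$ of them are low, so at least $0.04q$ stages end at a high mixer. These stages contribute at most $4/Q$ to $\mathbb E_j\omega_j(\bar B)$. By Lemma 5.3(d) and (5), $B$ is large.

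Otherwise there are $a<i^*<b$ with $o_a,o_b\le\eta w$. Obtain $S$ from $\bar B$ by deleting the cells outside $U$ in stages $a+1,\dots,b$ and in mixers $\beta_{a+1},\dots,\beta_b$. The terms of these stages and mixers become at most $\rho_\nu(U)\le\eta w$ in total. The other terms grow by at most $o_b\le\eta w$. Since $\rho(\bar B)-\rho(S)<\eta w$, the set $\bar B$ has $\sum_{a<i\le b}(\sigma_i+\mu_i)<3\eta w$. By Lemma 5.3(b), at most $4\eta m$ parties of the target are present. This contradicts liveness. ∎

Consider a descent that starts at a large set and passes only through live sets. If one of them is not large, then Lemma 6.4 applies to the first such set, and Lemma 6.3 to its predecessor. By $(\dagger)$, this event has gain $\eta w/2$. We never need a larger gain below, so **we may assume that such a descent ends at a large set**.

### 6.3 Descending through the target

From now on, $r_s(B)$ and $o(B)$ denote the quantities of the target for the set $\bar B$. Define
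$$\Pi(B)=\sum_{s=1}^{\Lambda}\min\{r_s(B),\,m/200\}-2o(B)\ \le\ 5w.$$
Let $\ell=2^{4m}$, $b_d=0$ and $b_{e-1}=b_e+m(d+1)(\ell m+b_e)$. These numbers do not depend on $T$. We take $T$ large enough that $\ell m\le w$.

**Lemma 6.5.** *There is a constant $c_1$, depending only on $m$ and $d$, such that the following holds. Let $h$ be a node of depth at most $e\le d$. Let $A$ be a large set with $r_\Lambda(A)<m/10$ and with at most $b_e$ decoys in $\nu$, all in the target. Then "$h$ sees $A$" has gain $\gamma(\Pi(A)-2w)-c_1e$.*

*Proof.* We use induction on $e$, and then on $|A|$. A leaf cannot see a large set, so $h$ is not a leaf. The claimed gain is at most $\eta w/2$. By Lemmas 6.2 and 6.3, we may assume that $\Pi(A)>2w$ and $\Delta_{\rm in}(A|U)<\eta w$.

Let $s\ge0$ be least with $r_s(A)<m/10$. For every $B\subseteq A$,
$$\Delta_{\rm in}(A|\bar B)\ \ge\ g_1(B):=\sum_{s<s'\le\Lambda}\big(r_{s'}(A)-r_{s'}(B)\big)-\big(o(A)-o(B)\big).\tag{8}$$
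To see this, delete from $\bar A$ the target cells outside $\bar B$ in layers greater than $s$. In those layers the minimum in (4) equals $r_{s'}$. The only other terms that can grow come from the deleted output cells.

If $s\le\ell$, then $\Pi(A)\le\ell m+g_1(\emptyset)+\Lambda\eta m\le w+1001\eta w<2w$. So $s>\ell$.

The *window cells* are the cells of $A$ in layers $s-\ell+1,\dots,s$ of the target. A *variant* of a window cell of party $v$ is any instruction obtained from its own by changing the added digit and the address digits $x_v^{s'}$ with $s'>s-\ell$. Let $\mathcal X^*$ be defined like the cube of $A$, except that each window cell may use any one of its variants, including its own instruction.

For each child $g$ of $h$ that is visible on the cube of $A$, define a set $S(g)$ of parties. It contains $v$ if some leaf of $g$, visible in $g$ on $\mathcal X^*$, tests the entry of a variant of a window cell of $v$. We split the event into two cases.

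**Case I: some such child has $|S(g)|\ge m/100$.** For each $v\in S(g)$ choose a leaf as above. Its visibility is witnessed by at most $d$ inputs in $\mathcal X^*$. Introduce a decoy in layer $s-\ell+1$ for each variant used in these inputs, and for each tested variant. This requires at most $b_{e-1}-b_e$ decoys.

Take a union bound over their fixed address digits, and require their random digits to produce the desired instructions. This costs a factor $O(K^{c_2})$, where $c_2$ depends only on $m$ and $d$.

It therefore suffices to bound the following event. The node $h$ sees a set $A^+$, consisting of $A$ and some of the new decoys, and a descent from $(h,A^+)$ reaches a child of $h$ with a set $B$ satisfying $r_{s-\ell}(B)\ge m/100$.

The decoys belong to parties that already have window cells. So $A^+$ has the same values of $r_{s'}$, $o$ and $\Delta_{\rm out}$ as $A$, and (8) holds for it. The descent is through live sets, so we may assume that $B$ is large. Layers up to $s-\ell$ contribute equally to $\Pi(A)$ and $\Pi(B)$. Hence
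$$\Pi(A)-\Pi(B)\le\ell m+g_1(B).$$
The child has depth at most $e-1$. By induction, $(\dagger)$ and (8), Case I has gain
$$\gamma(\Pi(B)-2w)-c_1(e-1)+\max\{0,g_1(B)\}-c_2.$$
This suffices if $c_1=c_2+\ell m$.

**Case II: every such child has $|S(g)|<m/100$.** Assume that $h$ is an OR; the other case is dual.

By the choice of $s$, at least $m/20$ parties $v$ have a cell $c_v\in A$ in a layer at least $s$. Fix one. Let $g$ be a visible child containing a visible leaf that tests the entry of $c_v$, and put $S=S(g)$. Let $A_S$ be $A$ without the window cells of parties outside $S$. Then $c_v\in A_S$. Define
$$h^S=\bigvee_{\text{children }g'\text{ of }h}\ \bigwedge_\xi g'[\xi].$$
Here $\xi$ chooses, for each cell of $A\setminus A_S$, a variant or no instruction. The formula $g'[\xi]$ evaluates $g'$ after applying these instructions, by shifting its tests. So $h^S$ has constant depth and polynomial size. Given $h$, $A$ and $S$, it is determined by the inputs of the target and by $x^1,\dots,x^{s-\ell}$.

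We claim that the trace $A_v$ of $h^S$ on $A_S$ contains $c_v$. By Observation 5.1, on the cube of $A_S$ all the formulas $g[\xi]$ have the same values. They also have the same visible leaves as $g$ has on the cube of $A$.

Take a point of the cube of $A$ at which $h$ selects $g$, and keep only its instructions from $A_S$. Every child $g'$ that had value 0 now has $\bigwedge_\xi g'[\xi]=0$, because one choice of $\xi$ restores the point. The conjunction for $g$ has the value that $g$ had. So $h^S$ selects this conjunction, which in turn selects its first child. This proves the claim.

For $0\le i\le4m$, let $P_i(v)$ be the set of parties with a cell of $A_v$ in a layer greater than $s-2^i$. These sets increase with $i$, contain $v$, and have size less than $m/100+m/10$. For each $v$, at most $m$ indices have $P_i(v)\ne P_{i+1}(v)$. So some $i<4m$ has $P_i(v)=P_{i+1}(v)$ for at least $3m/80$ parties $v$.

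Take the union of their sets $A_v$, one at a time, until the corresponding union $P$ of the sets $P_i(v)$ has size at least $m/30$. Call the result $A'$. Then $|P|<m/5$.

Put $s_0=s-2^{i+1}\ge s-\ell$. Descend from $(h,A)$, always choosing the half with larger $r_{s_0}$, until first reaching a set $B$ with $r_{s_0}(B)<m/100$. This must happen, since a leaf sees cells of only one party. Then $r_{s_0}(B)\ge m/200$. The descent is through live sets, so we may assume that $B$ is large. As $B\subsetneq A$, the induction hypothesis applies to it.

Fix $i$, $B$, and the sets $S$ and $A_v$ used to form $A'$. Let $E$ be the resulting event. Let $U^*$ consist of $\bar B$ and all ordinary target cells in layers at most $s_0$. The values of $\mathcal L(U^*)$ determine all the formulas $h^S$. Apply Lemma 5.2 successively to the sets $A_v$ and then to $A$. By (3),
$$\|E\|_{\bar B}\le\|E\|_{U^*}\lesssim K^{-\Delta_{\rm in}(A'|U^*)-\Delta_{\rm out}(A|\bar B)}.$$

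Beyond layer $s_0$, the set $A'\cup U^*$ involves fewer than $m/2$ parties, so the minimum in (4) equals $r_{s'}$ there. Delete its target cells outside $U^*$. In each of the $2^i$ layers $s_0<s'\le s-2^i$, the term drops by at least $m/30-m/100\ge m/50$. As in (8), only the deleted output cells can increase other terms. Hence
$$\Delta_{\rm in}(A'|U^*)\ \ge\ g_2:=2^im/50-\big(o(A)-o(B)\big).$$

We may therefore use $(\dagger)$ with $g'=\max\{0,g_1(B),g_2\}$. Layers up to $s_0$ contribute equally to $\Pi(A)$ and $\Pi(B)$. The next $2^{i+1}$ layers contribute at most $2^im/100$ to the difference. So
$$\Pi(A)-\Pi(B)\le g_1(B)+g_2\le2g'.$$
Since $\gamma\le\frac12$, this gives the claimed gain. ∎

### 6.4 Completing the proof of Theorem 6.1

The target was chosen with $o(A_0)\ge w/100$, so $r_\Lambda(A_0)\ge m/100$. Descend from $(h,A_0)$, always choosing the half with larger $r_\Lambda$, until reaching a set $B$ with $m/200\le r_\Lambda(B)<m/100$. The descent is through live sets, so we may assume that $B$ is large.

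Every layer contributes $m/200$ to $\Pi(B)$, and $o(B)\le w/100$. Thus $\Pi(B)\ge4.9w$. By Lemma 6.5 and $(\dagger)$, the event has gain $2.9\gamma w-c_1d$. The width $w$ is proportional to $T$, while $c_1d$ does not depend on $T$. So one sufficiently large $T$ makes this gain at least $\gamma w$ for every mixer of the network.

This proves Theorem 6.1, and with it Theorems 2.6 and 1.2. ∎

## 7 Open problems

**Problem 1.** Extend Theorem 1.2 to depth $o(\log n)$. Our bounds on the numbers of visible leaves and of decoys grow too quickly with the depth.

**Problem 2.** Is the AC⁰ formula size of $\mathrm{SUB}(G)$ always $n^{\mathrm{td}(G)-o(1)}$?

**Problem 3.** Do AC⁰ circuits for $\mathrm{SUB}(G)$ require size $n^{\Omega(\mathrm{tw}(G))}$, with a constant independent of the depth? A circuit of large enough constant depth can carry out the computation of Section 4 one layer at a time, so different hard instances are needed.
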